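\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\D}{\mathbb D}
\newcommand{\Hp}{\mathbb H}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\cH}{\mathcal H}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{quest}{Question}
\newtheorem*{definition}{Definition}

\begin{document}

\title{Herman's condition and Siegel disks: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ch\'eritat and Roesch proved that, for a polynomial with two finite critical values, a cycle of Siegel disks whose rotation number satisfies Herman's condition has a critical point on its boundary. We give a short proof, which compares the hyperbolic length of one curve with that of its lift. It applies to all polynomials and, together with a theorem of Herman, to all rational maps.
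\end{abstract}

\maketitle

\section{Introduction}

All rational maps in this article have degree at least two. A \emph{Siegel disk} of period $p$ of such a map $f$ is a Fatou component of period $p$ on which $f^p$ is conformally conjugate to a rotation $z\mapsto e^{2\pi i\theta}z$ of the unit disk $\D$. The irrational $\theta$ is its \emph{rotation number}. The most visible obstacle to extending the conjugacy is a critical point on the boundary.

\begin{quest}
For which rotation numbers must this obstacle be present?
\end{quest}

Examples due to Ghys and Herman show that it can be absent (see \cite[\S1]{CR}). The known positive answers concern the following class, which contains the Diophantine numbers and is described arithmetically in \cite{Y}.

\begin{definition}
An irrational number $\theta$ belongs to $\cH$ if all orientation-preserving analytic diffeomorphisms of the circle with rotation number $\theta$ are analytically linearizable.
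\end{definition}

Ghys \cite{G} treated the Siegel disks that are Jordan domains. Herman \cite{H} weakened this hypothesis; we quote his result in the form given in \cite{BF,CR}.

\begin{theorem*}[Herman]
Let $\Delta$ be a Siegel disk of period one of a rational map $f$, with rotation number in $\cH$. If $f$ is injective on $\partial\Delta$, then $\partial\Delta$ contains a critical point.
\end{theorem*}

The difficulty is to do without the injectivity hypothesis. Herman achieved this for $z^d+c$, and the next step was taken in \cite{CR}.

\begin{theorem*}[Ch\'eritat and Roesch]
If a polynomial has two finite critical values, then each of its cycles of Siegel disks with rotation number in $\cH$ includes a disk with a critical point on its boundary.
\end{theorem*}

They conjectured that the same holds for rational maps. We prove their theorem by an argument that never counts the critical values, and so we obtain the conjecture as well.

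\begin{theorem}[Main theorem]\label{thm:main}
Let $f$ be a polynomial, or more generally a rational map, and let $\Delta$ be a Siegel disk of $f$, of any period, with rotation number in $\cH$. Then one of the disks in the cycle of $\Delta$ has a critical point of $f$ on its boundary.
\end{theorem}

The new step is the following statement, which involves no arithmetic.

\begin{theorem}\label{thm:key}
Let $\Delta$ be a Siegel disk of period one of a rational map $f$. If $\partial\Delta$ contains no critical point, then the closure of $f^{-1}(\Delta)\setminus\Delta$ is disjoint from $\ov\Delta$.
\end{theorem}

For polynomials, our only deep input is Sullivan's theorem that every Fatou component of a rational map is eventually periodic \cite{Su}. The other tools are the Schwarz lemma, Crofton's formula and Carath\'eodory's kernel theorem. Herman's theorem is invoked only for maps that are not polynomials.

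\subsection{Remarks}

The proof in \cite{CR} distinguishes cases according to the position of the critical values relative to the filled-in Siegel disk. Besides Sullivan's theorem, it uses the separation theorem for periodic Fatou components, two theorems of Ma\~n\'e, polynomial-like maps, and a study of the symmetries of a hypothetical Lakes of Wada boundary. None of this is needed here. Since the number of critical values is irrelevant, we can also dispose of the period by passing to an iterate.

The idea behind Theorem~\ref{thm:key} is as follows. The complement of a large invariant subdisk of $\Delta$ is a hyperbolic plane. In it we take a nearly shortest curve around finitely many marked points, and lift it by $f$ with degree one. Up to bounded errors, the lift is no longer than the curve and still goes around the marked points. It also goes around the other preimages of the subdisk. If these come close to $\Delta$, they force an arbitrarily large amount of extra length.

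Comparing curves with their lifts in the hyperbolic metric is a basic device of Thurston's theory \cite{DH}. Playing a degenerating quantity against its pullback, up to an additive error, is the principle of Kahn's work \cite{K}, which Dudko and Lyubich \cite{DL} brought to Siegel disks. We borrow these ideas but use no result from these papers. Sullivan's theorem was applied to the complementary components of $\ov\Delta$ by Rogers \cite{R2}. Section~\ref{s:herman} is the argument of Ghys and Herman, and is close to \cite[\S5]{CR}.

\subsection{More about earlier work}

Rogers announced in \cite{R1} the case of polynomials with Diophantine rotation number. His full paper \cite{R2} leaves open the alternative that $\partial\Delta$ is an indecomposable continuum with a critical point in a bounded complementary component (see \cite[\S1.2]{CR}). The conclusion of Theorem~\ref{thm:main} was known for rotation numbers of bounded type, by Graczyk and \'Swi\k{a}tek \cite{GS} and by Zhang \cite{Z1}. For polynomials and almost every rotation number, see \cite{Z2}. Benini and Fagella \cite{BF} adapted the method of \cite{CR} to entire maps. The polynomial case of Theorem~\ref{thm:main} is one part of Conjecture~III in \cite{DLZ}. That conjecture also predicts that $\partial\Delta$ is a Jordan curve, which we do not prove.

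\section{Preliminaries}

This section contains no dynamics.

\subsection{Lengths and lines}

Let $\Hp$ be the hyperbolic plane of curvature $-1$, with length $\ell$ and open balls $B(x,t)$. A \emph{line} is a complete geodesic. A Jordan curve in $\Hp$ \emph{encloses} the points of the relatively compact domain that it bounds.

For a non-empty finite set $W\subset\Hp$, the hyperbolic metric of $\Hp\setminus W$ is $\rho_W$ times that of $\Hp$, for some function $\rho_W$. We write $\ell_W$ for the corresponding length. Let $x$ be at distance $t>0$ from $W$, and let $w\in W$ be nearest to $x$. The Schwarz lemma, applied to $B(x,t)\subset\Hp\setminus W\subset\Hp\setminus\{w\}$, gives
\begin{equation}\label{eq:schwarz}
1+\eta(t)\le\rho_W(x)\le\coth(t/2),
\end{equation}
where $\eta$ is a positive decreasing function.\footnote{Explicitly, $1+\eta(t)=(\sinh u)/u$ with $u=\log\coth(t/2)$.}

Fix an origin in $\Hp$ and describe a line $\lambda$ by the polar coordinates $(t,\alpha)$ of its point nearest to the origin. The measure $d\mu=\cosh t\,dt\,d\alpha$ on lines does not depend on the origin. \emph{Crofton's formula} \cite[Chapter~17]{Sa} states that
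\[
\int\#(\lambda\cap\sigma)\,d\mu(\lambda)=2\,\ell(\sigma)
\]
for every countable union $\sigma$ of smooth arcs. In particular, the perimeter of a convex polygon is the measure of the set of lines that meet it. The lines that meet a ball of radius $1$ have measure $b=2\pi\sinh1$. For a non-empty finite set $Z$ we put
\[
L(Z)=\mu\{\text{lines that meet the convex hull of }Z\}.
\]

\subsection{A short curve}

\begin{lemma}\label{lem:short}
For every $m$ there is a constant $C$ with the following property. If $\varnothing\ne Z\subset W\subset\Hp$ and $\#W\le m$, then there is a convex polygon whose boundary $\gamma$ avoids $W$, encloses $Z$, and satisfies
\[
\ell_W(\gamma)\le L(Z)+C.
\]
\end{lemma}

\begin{proof}
Start with the convex hull $Q$ of $Z$. As long as some $w\in W$ is at distance less than $1/3$ from $\partial Q$, replace $Q$ by the convex hull of $Q$ and an equilateral triangle of center $w$ and circumradius $1$. This triangle contains $B(w,1/3)$, so each $w$ is used at most once. A line that meets the new $Q$ but not the old one must meet the closed unit ball around $w$, so each step adds at most $b$ to the measure of the lines meeting $Q$.

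We end with a polygon that contains $Z$ in its interior, has at most $4m$ sides, and has perimeter at most $L(Z)+mb$. Its boundary $\gamma$ is at distance at least $1/3$ from $W$. By \eqref{eq:schwarz},
\[
\rho_W(x)-1\le 8\sum_{w\in W}e^{-\operatorname{dist}(x,w)}\qquad(x\in\gamma).
\]
The integral of $e^{-\operatorname{dist}(\cdot,w)}$ along any line is at most $2$. Hence $C=mb+64m^2$ works.
\end{proof}

\subsection{Long curves}

The next lemma says that enclosing many scattered punctures is costly. The set $E$ is a region of bounded size in which we will have no control over the curve.

\begin{lemma}\label{lem:long}
For every $m$ and $C>0$ there are $N$ and $T>0$ with the following property. In $\Hp$, let $Z$ be a non-empty set of at most $m$ points, let $E$ be a compact set covered by $m$ balls of radius $1$, and let $S$ be a set of $N$ points at distance at least $T$ from one another and from $E$. Let $\gamma'$ be a Jordan curve, piecewise smooth outside $E$, such that
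\begin{enumerate}
\item $\gamma'$ encloses $S$;
\item each point of $Z$ is joined, by a path in $E$, to a point enclosed by $\gamma'$.
\end{enumerate}
Then
\[
\ell_S(\gamma'\setminus E)>L(Z)+C.
\]
\end{lemma}

\begin{proof}
Put $M=C+mb$. Choose $K>0$ and then $N\ge2$ so that
\[
2\pi\sinh K-\pi mK>M,\qquad N\,\eta(K+1)>M,
\]
and let $T=2K+2$. Write $\sigma=\gamma'\setminus E$, and suppose that $\ell_S(\sigma)\le L(Z)+C$. Let $R$ be the domain enclosed by $\gamma'$, and let $\Lambda$ be the set of lines that meet $R$ but not the convex hull of $Z$.

A line that meets the convex hull of $Z$ and misses $E$ separates two points of $Z$. By (2) it separates two points of $R$, so it meets $R$. Any line that meets $R$ and misses $E$ meets $\sigma$ at least twice. The lines that meet $E$ have measure at most $mb$, so Crofton's formula gives $\ell(\sigma)\ge L(Z)+\mu(\Lambda)-mb$. Therefore
\begin{equation}\label{eq:budget}
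\mu(\Lambda)+\bigl(\ell_S(\sigma)-\ell(\sigma)\bigr)\le M,
\end{equation}
and both terms on the left are non-negative.

We claim that $R$ contains no ball $B(y,K)$. Suppose it does. Take $y$ as the origin, and draw at most $m$ rays from $y$ that cover $Z$. A line that misses these rays misses the convex hull of $Z$. The line $(t,\alpha)$ meets a given ray only if $\alpha$ differs from the direction of the ray by less than the angle of parallelism $\arcsin(1/\cosh t)\le\pi/(2\cosh t)$. Hence
\[
\mu(\Lambda)\ge\int_0^K\Bigl(2\pi-\frac{\pi m}{\cosh t}\Bigr)\cosh t\,dt=2\pi\sinh K-\pi mK>M,
\]
contrary to \eqref{eq:budget}.

By (1) and the claim, $\gamma'$ enters $B(y,K)$ for every $y\in S$. The $N\ge2$ balls $B(y,K+1)$ are disjoint from one another and from $E$, so $\sigma$ has length at least $1$ in each of them. Now \eqref{eq:schwarz} gives $\ell_S(\sigma)-\ell(\sigma)\ge N\eta(K+1)>M$, again contrary to \eqref{eq:budget}.
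\end{proof}

\section{Reduction of the Main Theorem}

\subsection{Setting up}

Let $\Delta$ be a Siegel disk of period one of a rational map $f$, with rotation number $\theta$ and linearizing map $\psi:\D\to\Delta$. For $0<r<1$, put
\[
\Delta_r=\psi(r\D),\qquad
\Omega_r=\Chat\setminus\ov{\Delta_r},\qquad
\Omega=\Chat\setminus\ov\Delta,\qquad
Y=f^{-1}(\Delta)\setminus\Delta.
\]
The map $f$ is a homeomorphism of the closed Jordan domain $\ov{\Delta_r}$. Every Fatou component other than $\Delta$ lies in $\Omega$. The set $Y$ is a non-empty union of such components.

The components of $\Omega$ are simply connected. Let $d_r$ be the hyperbolic distance in $\Omega_r$, and let $d$ be the hyperbolic distance in $\Omega$, taken to be infinite between different components. The domains $\Omega_r$ decrease as $r\to1$, and the interior of their intersection is $\Omega$. Fix $x\in\Omega$. By Carath\'eodory's kernel theorem \cite[Theorem~1.8]{P}, the Riemann maps $\D\to\Omega_r$ normalized at $x$ converge locally uniformly to the Riemann map of the component of $\Omega$ that contains $x$. Consequently
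\begin{equation}\label{eq:kernel}
d_r(x,x')\ \text{increases to}\ d(x,x')\ \text{as } r\to1,\qquad\text{for all }x,x'\in\Omega.
\end{equation}

\subsection{The two steps}

The first step is Theorem~\ref{thm:key}, proved in Section~\ref{s:key}. The second is classical, and is proved in Section~\ref{s:herman}.

\begin{proposition}[Herman's case]\label{prop:herman}
If $\ov Y\cap\ov\Delta=\varnothing$, then $\theta\notin\cH$.
\end{proposition}

\begin{proof}[Proof of the Main Theorem from Theorem~\ref{thm:key} and Proposition~\ref{prop:herman}]
Let $\Delta$ have period $p$ and rotation number in $\cH$. Applied to $f^p$, the two statements show that $f^p$ has a critical point $x\in\partial\Delta$. Then $f^i(x)$ is a critical point of $f$ for some $0\le i<p$. It lies in the Julia set and in the closure of $f^i(\Delta)$, hence on the boundary of $f^i(\Delta)$.
\end{proof}

\section{Proof of Herman's Case}\label{s:herman}

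\subsection{Polynomials}

Let $\Omega_\infty$ be the component of $\Omega$ that contains $\infty$. Any other component has its boundary in $\partial\Delta$, so it is a Fatou component by the maximum principle. It cannot be a component of $Y$, because $\ov Y$ misses $\partial\Delta$. Thus $\ov Y$ is a compact subset of $\Omega_\infty$.

Let $\phi_r$ and $\phi$ be the conformal maps from $\Omega_r$ and $\Omega_\infty$ onto $\Chat\setminus\ov\D$ that fix $\infty$ with positive derivative. Put $\kappa=\min_{\ov Y}|\phi|>1$. By the Schwarz lemma, $|\phi_r|\ge\kappa$ on $Y$. Since $f^{-1}(\ov{\Delta_r})\subset\ov{\Delta_r}\cup Y$, the map
\[
g_r=\phi_r\circ f\circ\phi_r^{-1}
\]
is defined on $1<|z|<\kappa$, where it satisfies $1<|g_r|<\infty$. It extends by reflection to $1/\kappa<|z|<\kappa$. On the unit circle it is conjugate to $f|_{\partial\Delta_r}$, so it is a diffeomorphism with rotation number $\theta$.

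As $g_r$ has degree one on the circle, the positive harmonic function $\log|g_r|$ has mean $\log t$ on $|z|=t$ for $1<t<\kappa$. By Harnack's inequality and the maximum principle, the $g_r$ are locally uniformly bounded on $1/\kappa<|z|<\kappa$. Let $g$ be a limit along a sequence $r\to1$. It maps the unit circle to itself with degree one. It also preserves each side of the circle, so it has no critical point on it. Thus $g$ is an analytic circle diffeomorphism, and its rotation number is $\theta$ by continuity. Since $\phi_r^{-1}\to\phi^{-1}$, we have $\phi^{-1}\circ g=f\circ\phi^{-1}$ on $1<|z|<\kappa$.

Suppose that $\theta\in\cH$. The linearization of $g$ extends to a neighborhood of the circle, so $g$ has an invariant Jordan curve in $1<|z|<\kappa$ that surrounds $\ov\D$. Its image under $\phi^{-1}$ is an $f$-invariant Jordan curve that surrounds $\ov\Delta$. By the maximum principle, the iterates of $f$ are bounded inside this curve. This is impossible, since $\partial\Delta$ lies in the Julia set. \qed

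\subsection{Rational maps}

Each point of $\Delta$ has exactly one preimage in the open set $\Chat\setminus\ov Y$, which contains $\ov\Delta$. Since $f$ is open, a point of $\ov\Delta$ can have neither two preimages nor a critical preimage in this set. So $f$ is injective on $\partial\Delta$ and has no critical point there. Herman's theorem gives $\theta\notin\cH$. \qed

\section{Proof of Theorem~\ref{thm:key}}\label{s:key}

Assume that $\partial\Delta$ contains no critical point and that $\ov Y$ meets $\ov\Delta$. We will lift a curve given by Lemma~\ref{lem:short} to a curve that violates Lemma~\ref{lem:long}. Let $V$ be the set of critical values of $f$.

\subsection{Marked points}

\begin{lemma}\label{lem:marks}
There is a non-empty finite set $Z$, with $V\cap\Omega\subset Z\subset\Omega$, that has the following property. For each $z\in Z$, the component of $\Omega$ containing $z$ contains a point $z'$ of the Fatou set such that $f(z')\in Z\cup\Delta$.
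\end{lemma}

\begin{proof}
Take a non-empty finite set $Z_0$ with $V\cap\Omega\subset Z_0\subset\Omega$. The Fatou set is non-empty, hence dense, so we can choose a Fatou component inside each component of $\Omega$ that meets $Z_0$. By Sullivan's theorem, these Fatou components and their forward images form a finite family $\mathcal U$. Pick a point $a_U$ in each $U\in\mathcal U$, and let
\[
Z=Z_0\cup\{a_U : U\in\mathcal U,\ U\neq\Delta\}.
\]
Each $z\in Z$ lies in the same component of $\Omega$ as some $U\in\mathcal U$. Take for $z'$ a preimage of $a_{f(U)}$ in $U$.
\end{proof}

\subsection{Moving critical values off the boundary}

Let $c$ be a critical point with $f(c)\in\partial\Delta$. Then $c\in\Omega$; this is the only use of the hypothesis on $\partial\Delta$. Choose a small Jordan domain $D_c\ni c$ that $f$ maps properly onto a round disk. Since $c$ is in the Julia set, we may assume that the sets $\ov{D_c}$ are pairwise disjoint, lie in $\Omega$, and contain no other critical point and none of the points $z'$.

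On each $D_c$, postcompose $f$ with a homeomorphism of $f(D_c)$ that is the identity near the boundary and sends $f(c)$ into $\Delta$. The result is a topological branched covering $F$ of the sphere. It equals $f$ outside the $D_c$, and \emph{all its critical values lie in $Z\cup\Delta$.} We use $F$ only to lift a curve. Lengths will be estimated with $f$.

\subsection{Choice of the subdisk}

Let $E\subset\Omega$ be a compact set that contains the $\ov{D_c}$ and, for each $z\in Z$, a path from $z$ to $z'$. Choose $m\ge\#(Z\cup V)$ such that $E$ is covered by $m$ balls of radius $1$ for $d$, with centers $e_1,\dots,e_m$. Let $C$ be given by Lemma~\ref{lem:short}, and then $N$ and $T$ by Lemma~\ref{lem:long}.

Closed balls for $d$ are compact subsets of $\Omega$, whereas by assumption $Y$ lies in no compact subset of $\Omega$. We can therefore pick, one point at a time, a set $S\subset Y$ of $N$ points whose $d$-distances from one another and from the $e_i$ exceed $T+1$.

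Now fix $r$ close to $1$. By \eqref{eq:kernel}, we may require that the same finitely many inequalities hold for $d_r$. We also require that $Z\cup\Delta_r$ contains the critical values of $F$, the points $F(z')$, and the set $F(S)=f(S)$.

From now on, the hyperbolic plane $\Hp$ is $\Omega_r$. Since $d_r\le d$, the set $E$ is covered by the unit balls of $\Hp$ centered at the $e_i$. So $Z$, $E$ and $S$ are as in Lemma~\ref{lem:long}.

\subsection{Lifting the short curve}

Apply Lemma~\ref{lem:short} to $Z$ and $W=Z\cup(V\cap\Omega_r)$. Let $\gamma$ be the resulting curve, and let $A$ be the closed annulus bounded by $\partial\Delta_r$ and $\gamma$. It is disjoint from $Z\cup\Delta_r$, so it contains no critical value of $F$.

Let $A'$ be the component of $F^{-1}(A)$ that contains $\partial\Delta_r$. Then $A'$ is a closed annulus, disjoint from $\Delta_r$, and $F:A'\to A$ is a covering. This covering has degree one on $\partial\Delta_r$, so it is a homeomorphism. Let $\gamma'$ be the other boundary curve of $A'$. Outside $E$ it is a lift of $\gamma$ by $f$, hence piecewise smooth.

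The domain enclosed by $\gamma'$ in $\Omega_r$ is $\Omega_r\setminus A'$. It contains every point of $\Omega_r$ that $F$ sends into $Z\cup\Delta_r$, and in particular it contains $S$ and the points $z'$. Lemma~\ref{lem:long} gives
\[
\ell_S(\gamma'\setminus E)>L(Z)+C.
\]

On the other hand, $f$ is a holomorphic covering from $f^{-1}(\Omega_r\setminus W)$ to $\Omega_r\setminus W$, hence a local isometry for the hyperbolic metrics. It maps $\gamma'\setminus E$ injectively into $\gamma$. Moreover $f^{-1}(\Omega_r\setminus W)\subset\Omega_r\setminus S$, because $f$ sends $\ov{\Delta_r}\cup S$ into $\ov{\Delta_r}$. By the Schwarz lemma and the choice of $\gamma$,
\[
\ell_S(\gamma'\setminus E)\le\ell_W(\gamma)\le L(Z)+C.
\]
This contradiction proves Theorem~\ref{thm:key}. \qed

\end{document}
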